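# Edge universality and the Gumbel law for self-normalized random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take a matrix with independent, identically distributed, symmetric entries and divide each row by its Euclidean norm. When the entries have tail index $\alpha\in(0,2)$, the normalized rows keep entries of order one and the circular law fails. We prove that the edge of the spectrum is nevertheless that of the real Ginibre ensemble. For every $\alpha>0$, the spectral radius has Gumbel fluctuations with exactly the Ginibre centering and scale. The eigenvalues and the ratios of moduli of the characteristic polynomial have the Ginibre statistics in windows of size $n^{-1/2}$ on the unit circle. No density or moment assumption is needed. The results hold for independent, exchangeable and sign-invariant unit rows that are not polynomially close to a signed coordinate vector.

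## 1. Introduction

For a square matrix with centered i.i.d. entries of variance $1/n$, the spectral radius tends to one [3]. When all moments are finite, much finer information is available. The local eigenvalue statistics on the unit circle are those of the Ginibre ensemble. This was shown by Tao and Vu [22] under four moment matching and by Cipolloni, Erdős and Schröder [7] in general. The spectral radius has Gumbel fluctuations. This is due to Rider and Sinclair [21] for real Gaussian entries and to Cipolloni, Erdős and Xu [9] for general complex entries. Edge universality also holds for Erdős–Rényi digraphs with polynomially growing degree [14].

In all these models the individual entries are small. Less is known when a typical row contains entries of order one. For digraphs of bounded mean degree, recent work concerns the limiting spectral measure and the position of its edge [15, 10]. For i.i.d. entries with tail index $\alpha<2$, the limiting measure has unbounded support [2], so there is no edge. In the Hermitian setting, edge universality at bounded degree was obtained for regular graphs in [18].

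François, Heiny and Hu [13] studied the *self-normalized* matrix $Y_n$, whose rows are those of an i.i.d. matrix divided by their norms. For symmetric entries with tail index $\alpha\in(0,2)$, they proved that outside the unit disk the characteristic polynomial converges to a non-Gaussian limit which depends on $\alpha$. They deduced that the spectral radius satisfies $\rho(Y_n)\le 1+o(1)$ in probability and conjectured that it tends to one. Heiny and Louvaris [16] proved this for entries with a bounded density. They also identified the limiting spectral measure, which depends on $\alpha$.

We determine the fluctuations at the edge. The tail index disappears from them entirely, even from the constants:
$$\rho(Y_n)=1+\sqrt{\frac{\gamma_n}{4n}}+\frac{\mathcal G_n}{\sqrt{4n\gamma_n}},\qquad \gamma_n=\log\frac{n}{2\pi(\log n)^2},$$
where $\mathcal G_n$ converges to the Gumbel law of [21]. The local statistics on the unit circle are also those of the real Ginibre ensemble.

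Here is the heuristic reason. Replacing one row by a Gaussian row changes an edge statistic by a fourth-order term of size $1/n$, which is too large to be summed over the rows. This term is proportional to the empirical fourth cumulant of the coordinates of a right eigenvector $u$. The equation $zu_i=\langle \mathbf y_i,u\rangle$, with $|z|=|\mathbf y_i|=1$, multiplies that cumulant by $\mathbb E\sum_jY_{ij}^4<1$. So the cumulant must vanish. Section 4.5 makes this precise for resolvents. The remaining difficulty is that $Y_n$ has short cycles with weights of order one and that no local law is available for it.

Several tools come from earlier work. The comparison is a Lindeberg argument [5], performed on whole rows as for correlation matrices in [20], and applied to the Hermitization at scale $n^{-3/4}$ as in [7]. Interpolating by mixtures, and using the comparison to prove its own a priori bounds, are ideas of Knowles and Yin [19]. Re-expansion of a dangerous term appears, with a different mechanism, in [8, 9]. Smooth maxima are used as in [6], and second moments of determinants as in [3, 13]. The approximate inverse in Section 4.2 imitates the mollifiers of analytic number theory.

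### The model

Let $(X_{ij})$ be i.i.d., real, symmetric and not identically zero, and put
$$Y_{ij}=\frac{X_{ij}}{(X_{i1}^2+\dots+X_{in}^2)^{1/2}},\qquad i,j\in[n].\tag{1.1}$$
If $X_{11}$ has an atom at zero, the rows are conditioned to be nonzero.

More generally, we let $Y_n$ have i.i.d. rows $\mathbf y_1,\dots,\mathbf y_n$ whose law is carried by the unit sphere of $\mathbb R^n$ and is invariant under permutations and sign changes of the coordinates. We write $W_n$ for the real Ginibre matrix, with i.i.d. $\mathcal N(0,1/n)$ entries.

### Notation

The Euclidean norm is $|x|$, the $\ell^p$ norm is $|x|_p$, and the Frobenius norm is $\|\cdot\|_F$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(n^{-D})$ for every $D$. We write $U\prec V$, or $U=O_\prec(V)$, if $|U|\le n^\varepsilon V$ w.o.p. for every $\varepsilon>0$, uniformly in the parameters. In expectations of polynomially bounded variables, we discard the complements of such events without writing the error. The letter $\varepsilon$ denotes an arbitrarily small positive constant.

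### Organization of the paper

Section 2 states the results, and Section 3 deduces them from three propositions. These are proved in Sections 4, 5 and 6.

## 2. Main results

### 2.1. Non-degenerate rows

**Definition 2.1** (Non-degenerate rows). The rows are *non-degenerate* if, for every $\varepsilon>0$,
$$\mathbb P\big(|\mathbf y_1|_\infty>1-n^{-\varepsilon}\big)\to0 .$$

**Lemma 2.2** (Self-normalized rows). *The rows of (1.1) are non-degenerate if $|X_{11}|$ is regularly varying with index $\alpha>0$, or if $X_{11}$ is in the domain of attraction of the normal law.*

*Proof.* Let $M_1\ge M_2$ be the two largest of the $|X_{1j}|$. Then $1-|\mathbf y_1|_\infty^2\ge M_2^2/(2M_1^2)$. It therefore suffices that $\log(M_1/M_2)/\log n\to0$ in probability. Under regular variation with $\alpha>0$, the ratio $M_1/M_2$ is tight. In the normal domain, $\mathbb E|\mathbf y_1|_4^4\to0$ by [13, Lemma 4.1]. ∎

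### 2.2. Spectral radius and edge statistics

For $x\in\mathbb R$, put $r_n(x)=1+\sqrt{\gamma_n/(4n)}+x/\sqrt{4n\gamma_n}$.

**Theorem 2.3** (Gumbel law). *If the rows are non-degenerate, then for every $x\in\mathbb R$,*
$$\mathbb P\big(\rho(Y_n)\le r_n(x)\big)\to\exp\big(-\tfrac12e^{-x}\big).$$

In particular $\rho(Y_n)\to1$ in probability without any density assumption, and $\mathbb P(\rho(Y_n)>1)\to1$.

**Theorem 2.4** (Edge universality). *Assume that the rows are non-degenerate, and fix $z_0$ with $|z_0|=1$. For a matrix $M$ with eigenvalues $\lambda_j$, let $\Phi(M)$ be a vector of finitely many statistics of the forms*
$$\sum_{j}f\big(\sqrt n(\lambda_j-z_0)\big)\qquad\text{and}\qquad\log\left|\frac{\det(M-z_0-w/\sqrt n)}{\det(M-z_0-w'/\sqrt n)}\right| .$$
*Here $f\in C_c^\infty(\mathbb C)$ is real, and $w,w'\in\mathbb C$ are fixed and are non-real if $z_0=\pm1$. Then, for every bounded Lipschitz function $\phi$,*
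$$\mathbb E\,\phi(\Phi(Y_n))-\mathbb E\,\phi(\Phi(W_n))\to0 .$$

The Ginibre limits at $z_0=\pm1$ and at non-real $z_0$ are described in [4].

### 2.3. The boundary case $\alpha=0$

The criterion in the proof of Lemma 2.2 also covers some slowly varying tails. An example is $\mathbb P(|X_{11}|>x)=\exp(-(\log x)^\beta)$ with $1/2<\beta<1$, for which $\log(M_1/M_2)$ has order $(\log n)^{1/\beta-1}$. These laws have no finite moment of positive order.

Some non-degeneracy is necessary. If every row is a signed coordinate vector, then $\rho(Y_n)=1$ identically [13, Section 5.1]. By contrast, rows with exactly two entries $\pm1/\sqrt2$ already satisfy both theorems.

### 2.4. Open questions

- Tails of the form $(\log x)^{-\beta}$ are not covered. We expect the Ginibre behavior to persist until $1-\mathbb E|\mathbf y_1|_4^4$ is of order $n^{-1/2}$, up to logarithms.
- The proofs use sign invariance throughout. We do not treat non-symmetric entries.

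## 3. Proof of Theorems 2.3 and 2.4

Fix $\tau=10^{-3}$ and an arbitrary constant $C_0\geq 1$. Put
$$\delta=n^{-3\tau},\qquad \eta_0=n^{-3/4-\tau},\qquad \mathcal A=\{z:1-C_0n^{-1/2}\le|z|\le1+\delta\}.$$
For a matrix $M$, let $s_j$ be the singular values of $M-z$, and set
$$\ell(z,\eta)=\sum_j\log(s_j^2+\eta^2),\qquad N(z,\eta)=\sum_j\frac{\eta^2}{s_j^2+\eta^2},\qquad \mathcal R(z)=\|(M-z)^{-1}\|_F .$$
Since $x\le\log(1+3x)\le3x$ on $[0,1]$,
$$N(z,\eta)\le\ell(z,2\eta)-\ell(z,\eta)\le3N(z,\eta).\tag{3.1}$$
Let $J(z)=\ell(z,2\eta_0)-\ell(z,\eta_0)$. Then $J\ge\log4$ at every eigenvalue, and
$$J\le3\eta_0^2\mathcal R^2,\qquad\qquad J\le\tfrac1{10}\ \Longrightarrow\ \eta_0^2\mathcal R^2\le\tfrac{10}9J.\tag{3.2}$$

An *increment* is a statistic $\ell(z,\eta)-\ell(z',\eta')$ with $z,z'\in\mathcal A$, $|z-z'|\le n^{-1/2}\log n$ and $\eta,\eta'\in[\eta_0,2\eta_0]$. For a finite set $\mathcal U$ and a smooth $F:\mathbb R^{\mathcal U}\to\mathbb R$, define
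$$[F]_R(x)=\sum_{k=1}^5\ \sum_{\mathbf u\in\mathcal U^k}\ \sup_{|x'-x|_\infty\le R}|\partial_{\mathbf u}F(x')|.$$

Cycles and paths on $[n]$ are directed and have no repeated vertex. Loops count as cycles. The weight $M_\gamma$ is the product of the entries along $\gamma$. A cycle is *heavy* if $|M_\gamma|>n^{-\tau}$. Let $B$ be the set of vertices on heavy cycles of $Y_n$, and let $Y^\circ$ be $Y_n$ with the rows in $B$ set to zero.

**Proposition 3.1** (Comparison). *W.o.p., $\rho(Y^\circ)<1+\delta$. Moreover, let $\mathbf x(M)$ be a vector of increments, and suppose that $|F|\le1$ and $[F]_{n^{-\tau}}\le n^\tau$ everywhere. Then*
$$\mathbb EF(\mathbf x(Y^\circ))-\mathbb EF(\mathbf x(W_n))\to0 .$$

**Proposition 3.2** (Heavy cycles). *Let $Y(s)=Y^\circ+s(Y_n-Y^\circ)$. The supremum of $|x(Y(s))-x(Y^\circ)|$ over all $s\in[0,1]$ and all increments $x$ tends to zero in probability.*

**Proposition 3.3** (Gaussian pseudospectrum). *The following hold for $M=W_n$.*

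*(a) For fixed $x$, the maximum of $J$ over the circles $|z|=r_n(x)$ and $|z|=1+\delta$ tends to zero in probability.*

*(b) Let $|z_0|=1$ and $z=z_0+w/\sqrt n$. Then $\mathbb E[\ell(z,\eta_0)-\ell(z,0)]\to0$ in $L^1(|w|\le C_0)$. The convergence also holds at each such $w$, unless $z_0$ and $w$ are both real.*

*Proof of Theorem 2.3.* Put $r=r_n(x)$. Let $m_1$ be the maximum of $J$ on the annulus $r\le|z|\le1+\delta$, and $m_0$ its maximum on the two boundary circles.

The function $J$ is $n^C$-Lipschitz. So each $m_i$ is within $O(1/\log n)$ of a smooth maximum $\beta^{-1}\log\sum_ue^{\beta J(z_u)}$, where $\beta=\log^2n$ and the $z_u$ form a net of polynomial size. The derivatives of order $k$ of the smooth maximum are $\beta^{k-1}$ times polynomials in the Gibbs weights, and each distinct index carries at least one weight. These weights change by a bounded factor when the argument moves by $n^{-\tau}$. Hence a fixed smooth test function of the smooth maximum has $[F]_{n^{-\tau}}\le C\beta^5$.

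Propositions 3.1 and 3.2 now give
$$\mathbb E\phi(m_i(Y_n))-\mathbb E\phi(m_i(W_n))\to0$$
for bounded $\phi$ with bounded derivatives. With Proposition 3.3(a), they also give $\sup_sm_0(Y(s))\to0$ in probability. Thus, with probability tending to one, no eigenvalue of $Y(s)$ crosses $|z|=1+\delta$, and $\rho(Y_n)<1+\delta$.

Suppose that $m_0\le1/10$. If the annulus contains an eigenvalue, then $m_1\ge\log4$. Otherwise $\mathcal R$ is subharmonic on the annulus, and (3.2) gives $m_1\le1/3$. Choose $\phi$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. We obtain
$$\mathbb P(\rho(Y_n)\le r)-\mathbb P(\rho(W_n)\le r)\to0 .$$
The last probability tends to $\exp(-e^{-x}/2)$ by [21, Theorem 1.1]. ∎

*Proof of Theorem 2.4.* Take $C_0$ large, put $z=z_0+w/\sqrt n$, and define on $|w|<C_0$ the subharmonic functions
$$u_n(w)=\ell(z,0)-\ell(z_0,\eta_0)\ \le\ v_n(w)=\ell(z,\eta_0)-\ell(z_0,\eta_0).$$
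The two kinds of statistics are $\frac1{4\pi}\int u_n\Delta f$ and $\frac12(u_n(w)-u_n(w'))$.

After approximating integrals by Riemann sums, Propositions 3.1 and 3.2 prove the assertion with $v_n$ in place of $u_n$. They also transfer two facts from $W_n$ to $Y_n$. First, $J(z)\to0$ in probability, both in measure in $w$ and at the finitely many points under consideration. Second, the Riesz masses of $v_n$ on compact sets are tight. For $W_n$, both facts follow from Proposition 3.3(b), the bound $J\le3(v_n-u_n)$, and the density bounds recalled in Section 6.

By (3.2), $v_n-u_n\le\frac{10}9J$ wherever $J\le1/10$. This settles the determinants, and shows that $v_n-u_n\to0$ in measure. It remains to upgrade this to convergence in $L^1_{\rm loc}$.

By tightness, it is enough to treat deterministic sequences with locally bounded Riesz masses. On a smaller disk, subtract the same harmonic function from $u_n$ and $v_n$, so that $v_n$ becomes a logarithmic potential of bounded mass. Both sequences are then bounded above, and neither has a subsequence tending locally uniformly to $-\infty$. Such sequences of subharmonic functions are precompact in $L^1_{\rm loc}$ [17, Theorem 4.1.9]. Hence their difference tends to zero there. ∎

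## 4. Comparison with the Ginibre ensemble: proof of Proposition 3.1

### 4.1. Interpolation and cycle counts

Let $\nu_1$ be the law of a row of $Y_n$. Let $\nu_0$ be $\mathcal N(0,I/n)$ conditioned on $\{|\mathbf y|\le3/2,\ |\mathbf y|_\infty\le1/2\}$, rescaled by a factor $1+O(e^{-cn})$ so that $\mathbb E|\mathbf y|^2=1$. In this section $Y$ has i.i.d. rows of law $\nu_t=(1-t)\nu_0+t\nu_1$. All bounds are uniform in $t\in[0,1]$.

Put $\lambda_t=\mathbb E_t|\mathbf y|_4^4$, $\theta=(1-\lambda_1)/2$ and $K=\lceil\theta^{-1}\log^2n\rceil$. Non-degeneracy gives $K=n^{o(1)}$. We have
$$|\mathbf y|\le2,\quad|\mathbf y|_\infty\le1,\quad\mathbb Ey_1^2=\tfrac1n,\quad\mathbb E|\mathbf y|^4=1+O(\tfrac1n),\quad\lambda_t\le1-\theta,\quad\mathbb Ey_1^2\cdots y_d^2\le C_dn^{-d}.\tag{4.1}$$
The signs of the entries can be taken i.i.d. and independent of the moduli.

A vertex of a digraph is *branching* if its in-degree or its out-degree is at least two. If an edge set $E$ has degrees at most $d$ and has $m$ branching vertices, then (4.1) gives
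$$\mathbb E\prod_{e\in E}Y_e^2\le C_d^{\,m}\,n^{-|E|}.\tag{4.2}$$

For $S\subset[n]$, define $Y^S$ by setting to zero first the rows in $S$, and then the rows on heavy cycles of the resulting matrix. Thus $Y^\varnothing=Y^\circ$. The remaining rows are called *active*. The matrix $Y^S$ is independent of the rows in $S$, and the set of active rows depends only on the moduli. If $i$ is active in $Y^S$, then
$$Y^S=Y^{S\cup i}+e_i\mathbf y_i^\top.$$
A bound *for small $S$* is one that holds uniformly over $|S|\le CK$, for every fixed $C$.

We shall count graphs by cutting them at special vertices into *segments*, whose inner vertices have one incoming and one outgoing edge. A segment is described by its two ends and its length. Hence, up to isomorphism, there are at most
$$(C_rL^3)^m\tag{4.3}$$
graphs with at most $rL$ edges and at most $m$ segments, when each segment carries one of $C_r$ labels.

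**Lemma 4.1** (Heavy cycles through a vertex). *W.o.p., all heavy cycles have length at most $K$. Moreover, $\sum_iY_{ij}^2\prec1$ and*
$$\mathbb P\big(i\in B\mid(\mathbf y_k)_{k\ne i}\big)\prec n^{4\tau-1}.$$
*For small $S$ and $S'$, the matrices $Y^S$ and $Y^{S'}$ differ in $O_\prec(n^{4\tau})$ rows.*

*Proof.* The column sum is a sum of independent $[0,1]$-valued variables with total mean one, so it is $O_\prec(1)$.

Let $Z_i=\sum_\pi Y_\pi^4$, where the sum is over paths ending at $i$, including the trivial one. Paths of length $k$ contribute at most $(1-\theta)^k$ in expectation, and the same bound holds for the sum of $Y_\gamma^4$ over cycles of length $k$. So lengths above $K$ can be discarded.

Expand $\mathbb EZ_i^r$. The union of the $r$ paths has $v$ vertices and $v-1+g$ edges for some $g\ge0$. It has at most $2g+r$ branching vertices. Cutting at these, at $i$ and at the starting points gives at most $3g+2r$ segments. Label each segment by the set of paths that use it. By (4.2) and (4.3),
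$$\mathbb EZ_i^r\le\sum_{g\ge0}(C_rK^3)^{3g+2r}n^{-g}=n^{o(1)}.$$
Hence $Z_i\prec1$.

At most $n^{4\tau}Z_i$ heavy cycles pass through $i$. Since $Z_i$ does not involve row $i$, their conditional expected number is at most $n^{4\tau}Z_i/n$. The remaining assertions follow. ∎

### 4.2. The characteristic polynomial at distance $\delta$

**Lemma 4.2** (Approximate inverse). *Let $M$ be a random matrix with entries in $[-1,1]$, with i.i.d. uniform signs independent of the moduli, satisfying (4.2), and with no heavy cycle. Let $p(w)=\det(I-wM)$, and let $p_j$ be the same polynomial after row $j$ is set to zero. Then, simultaneously for $|w|\le1/(1+\delta)$,*
$$\log|p(w)|\ge-2\log^2n\quad\text{w.o.p.},\qquad\qquad p(w)/p_j(w)=1+O_\prec(n^{-\tau}).$$

*Proof.* Put $x_\gamma=w^{|\gamma|}M_\gamma$. Summing over families $\sigma$ of disjoint cycles, we have $p=\sum_\sigma\prod_{\gamma\in\sigma}(-x_\gamma)$. Define
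$$q=\sum_\sigma\prod_{\gamma\in\sigma}(x_\gamma+x_\gamma^2),$$
and define $q_j$ likewise. Let $L=\lceil\delta^{-2}\rceil$, and let $[\cdot]_L$ denote truncation at degree $L$. We claim that, for $|w|\le1$,
$$\Sigma_1=[pq]_L-1\prec n^{-\tau},\qquad\Sigma_2=[(p-p_j)q_j]_L\prec n^{-\tau}.\tag{4.4}$$

The terms of both sums are indexed by triples of families $(\sigma,\sigma',\sigma'')$, where $\sigma''\subset\sigma'$ lists the squared cycles. Call a component of a graph *free* if it is a single cycle which, in the case of $\Sigma_2$, avoids $j$. A free component of a triple contributes one of
$$-x_\gamma,\quad x_\gamma,\quad-x_\gamma^2,\quad x_\gamma^2,\quad-x_\gamma^3 .$$
The first four possibilities cancel in pairs of equal degree. So we may keep only the nonempty triples in which every free component has multiplicity three.

Expand $\mathbb E|\Sigma_i|^r$ for even $r$. After averaging over signs, only those $r$-tuples of triples survive in which every edge of the union has even multiplicity. Suppose that the union has $m$ free components, and call the rest its *core*. Let $g\ge0$ be the number of edges minus the number of vertices.

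Every vertex has in-degree and out-degree at least one, so there are at most $2g$ branching vertices. Cutting the core at these, and at $j$ in the case of $\Sigma_2$, gives at most $3g+1$ segments. Along a segment, the set of the $3r$ families that use an edge is constant. Select two families on each segment. The selected families belong to at most $6g+2$ triples.

Every other triple that meets the core has a cycle there, whose weight we bound by $n^{-\tau}$. Every triple that avoids the core uses a free component. A free component used by $k$ triples has even multiplicity $3k$, so $k\ge2$. It can therefore give up $3k-2\ge k+1$ factors $n^{-\tau}$ and keep multiplicity two. Altogether the term is at most
$$n^{-\tau(r-6g-2+m)}\prod_eM_e^2,$$
where the product is over the edges of the union.

By (4.2), the sum over the free components is at most $\exp(2^rn^{-\tau}\sum_{k\le L}1/k)=O(1)$. By (4.2) and (4.3), we conclude that
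$$\mathbb E|\Sigma_i|^r\le C_r\sum_{g\ge0}(C_rL^3)^{3g+1}n^{-g}n^{-\tau(r-6g-2)}\le C_r'L^3n^{-\tau(r-2)}.$$
Since $r$ is arbitrary, (4.4) follows. It holds simultaneously in $w$, because the degrees are at most $L$.

By (4.2), each coefficient of $p$ has second moment at most one. A coefficient of $q$ has the form $\sum_{\sigma_2}M_{\sigma_2}^2\sum_{\sigma_1}M_{\sigma_1}$, where $\sigma_1$ is disjoint from $\sigma_2$ and its size is determined by that of $\sigma_2$. The sign average of the modulus of the inner sum is at most $1+\sum M_{\sigma_1}^2$. So this coefficient has first absolute moment at most $2(n+1)$.

Thus all coefficients are w.o.p. at most $e^{\log^2n}$, while $|w|^L\le e^{-1/(2\delta)}$. Therefore $p[q]_L-1$, $p_j[q_j]_L-1$ and $(p-p_j)[q_j]_L$ are all $O_\prec(n^{-\tau})$. Both assertions follow. ∎

**Corollary 4.3** (Initial estimates). *For small $S$, w.o.p. $\rho(Y^S)<1+\delta$. If $|z|=1+\delta$ and $A=Y^S-z$, then*
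$$|A^{-1}e_i|^2+|(A^*)^{-1}e_i|^2\prec n^{1-2\tau},\qquad N(z,\eta)\prec1+n\eta^{4/3}.$$

*Proof.* Lemma 4.2 applies to $Y^S$ and gives the first assertion.

It also applies after row $i$ is replaced by an independent vector $\xi$ of i.i.d. signs $\pm n^{-1/2}$. Let $A_i+z$ be $Y^S$ with row $i$ set to zero. The ratio of determinants is then $1+\xi^\top A_i^{-1}e_i$, so $\xi^\top A_i^{-1}e_i\prec n^{-\tau}$. The Paley–Zygmund inequality in $\xi$ yields $|A_i^{-1}e_i|^2\prec n^{1-2\tau}$. Finally, $A^{-1}e_i=(p_i/p)(1/z)\,A_i^{-1}e_i$. The same argument applies to the transpose.

For the last bound, write $e^{\ell(z,\eta)}=\sum_{|I|=|I'|}\eta^{2(n-|I|)}|\det A_{II'}|^2$. Distinct monomials of a minor are orthogonal. Let $n-m$ be the number of factors $z$ in a monomial, and let $j=n-|I|$. Then (4.2) gives, coefficientwise in $\eta^2$,
$$\mathbb Ee^{\ell(z,\eta)}\le|z|^{2n}\sum_{m=0}^n e^{-m(m-1)/2n}\,|z|^{-2m}\sum_{j=0}^m\binom mj\frac{(n\eta^2)^j}{j!}.\tag{4.5}$$
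The inner sum is at most $e^{2\eta\sqrt{mn}}$. So the right-hand side is at most $Cn|z|^{2n}e^{Cn\eta^{4/3}}$. Lemma 4.2 gives $\ell(z,0)\ge2n\log|z|-4\log^2n$. We conclude by Markov's inequality and $N\le\ell(z,\eta)-\ell(z,0)$. ∎

### 4.3. Resolvent identities

For $\zeta=(z,\eta)$ and $A=M-z$, put
$$H=\begin{pmatrix}0&A\\A^*&0\end{pmatrix},\qquad G=(H-\mathrm i\eta)^{-1},\qquad G_{xy}=x^*Gy,\qquad\|x\|^2=\eta|Gx|^2 .$$
All vectors below lie in one of the two summands of $\mathbb C^n\oplus\mathbb C^n$. We then have $G_{xx}=\mathrm i\|x\|^2$ and $|G_{xy}|=|G_{yx}|$. If $x$ and $y$ lie in the same summand, then $|G_{xy}|\le\|x\|\|y\|$. The spectral theorem and the resolvent identity give
$$|\nabla_\zeta G_{xy}|\le\frac{C\|x\|\|y\|}\eta,\qquad\|x\|_{z,\eta'}^2\le\Big(\frac\eta{\eta'}\vee\frac{\eta'}\eta\Big)\|x\|_{z,\eta}^2,\qquad\|x\|_{z',\eta}\le\Big(1+\frac{|z-z'|}\eta\Big)\|x\|_{z,\eta}.\tag{4.6}$$

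Suppose that $H=H^0+ab^*+ba^*$, with $a$ in the first summand and $b$ in the second. Put $g=G^0_{ba}$ and $D=|1+g|^2+\|a\|_0^2\|b\|_0^2$. Inverting a $2\times2$ matrix gives
$$\ell-\ell^0=\log D,\qquad\|a\|^2=\frac{\|a\|_0^2}D,\qquad\|b\|^2=\frac{\|b\|_0^2}D,\qquad Gb=\frac{(1+g)G^0b-\mathrm i\|b\|_0^2\,G^0a}D.\tag{4.7}$$
For $x$ in the first summand, the identity $Gx-G^0x=-G^0_{bx}\,Ga-G^0_{ax}\,Gb$ gives
$$\big|\|x\|-\|x\|_0\big|\le\|a\|\,|G^0_{bx}|+\|b\|\,\|a\|_0\|x\|_0.\tag{4.8}$$

Quantities computed for $M=Y^S$ carry the index $S$. Let
$$a_i=(e_i,0),\qquad b_i=(0,\mathbf y_i),\qquad c_i=(0,e_i),$$
and let $\mathcal V$ be the set of these $3n$ vectors. Put $\Lambda^S=\max_{x\in\mathcal V}\|x\|_S^2$. Let $g_i^S=G^{S\cup i}_{b_ia_i}$ if $i$ is active in $Y^S$, and $g_i^S=0$ otherwise. Note that $N=\eta\sum_i\|a_i\|^2=\eta\sum_i\|c_i\|^2$. We have
$$Ha_i=b_i\mathbf 1_{\{i\text{ active}\}}-\bar zc_i,\qquad\qquad\|GH\|_{\rm op}\le1.\tag{4.9}$$
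It follows that
$$\|b_i\|^2\prec\eta+\max_k\|c_k\|^2,\qquad|G_{a_lb_i}|\prec1+\max_k|G_{a_lc_k}|.\tag{4.10}$$
For active $i$ this is (4.9). For inactive $i$, the signs of $\mathbf y_i$ are independent of $Y^S$ given the moduli, and Khintchine's inequality applies.

### 4.4. From averaged to entrywise bounds

**Proposition 4.4** (Delocalization). *Let $z\in\mathcal A$, $1/n\le\eta\le\delta$ and $\eta\le\psi\le 1$. Suppose that, for small $S$,*
$$\Lambda^S+\max_i|g_i^S|\prec n^{-\tau/2},\qquad N^S\prec n\eta\psi .$$
*Then, for small $S$, we have $\Lambda^S\prec\psi$ and $G^S_{xy}\prec1$ for all $x,y\in\mathcal V$.*

*Proof.* Fix an integer $p\ge2$. For numbers $t_k\ge0$, put $T=\sum t_k$ and $U=\sum_kt_k(T-t_k)^{p-1}$. If $t_*$ is the largest $t_k$, then $T^p-t_*^p\le p(T-t_*)T^{p-1}\le C_pU$.

Let $h$ be a nonnegative Hermitian form, let $v$ have independent uniform signs, and take $t_k=v_k^2h(e_k)$. Expanding and averaging over the signs gives
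$$\mathbb E_{\rm signs}\,h(v)^p\le\sum_kt_k^p+C_pU,\qquad\qquad T^p\le\sum_kt_k^p+C_pU.\tag{4.11}$$

*Step 1: the vectors $c_k$.* Let $h^S(v)$ be either $\|(0,v)\|_S^2/\psi$ or $|a_l^*G^S(0,v)|^2$, with $l$ fixed. Write $\langle h^q\rangle=n^{-1}\sum_kh(e_k)^q$. In both cases $\langle h^S\rangle\prec1$. For the second form, this is because $\langle h^S\rangle\le\|a_l\|^2/(n\eta)$.

By (4.7) and (4.9), w.o.p.,
$$h^S(e_k)^{1/2}\le C+(1+n^{-\tau/4})\,\mathbf 1_{\{k\notin S\}}\,h^{S\cup k}(\mathbf y_k)^{1/2}.$$
The row $\mathbf y_k$ is independent of $h=h^{S\cup k}$. By (4.11), (4.1) and Hölder's inequality,
$$\mathbb E_{\mathbf y_k}h(\mathbf y_k)^p\le(1-\theta)\langle h^p\rangle+C_p\langle h\rangle\langle h^{p-1}\rangle .$$
Let $m_s$ be the maximum of $\mathbb Eh^S(e_k)^p$ over $k$ and $|S|\le s$. Since $\theta^{-1}=n^{o(1)}$, Young's inequality gives
$$m_s\le(1-\theta/2)\,m_{s+1}+n^{\varepsilon}.$$
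Iterate $K$ times, and use the deterministic bound $m_{s+K}\le n^{Cp}$. We get $m_s\le n^{2\varepsilon}$. As $p$ is arbitrary, $h^S(e_k)\prec1$. With (4.10), this proves everything except the bound on $\|a_j\|$.

*Step 2: reduction to a column.* The columns are not independent, so the vectors $a_j$ need a different argument. Suppose that row $j$ of $Y^S$ is zero, and let $\mathbf v=(Y^Se_j,0)$. Since $Hc_j=\mathbf v-za_j$, we have $\big||z|\|a_j\|-\|\mathbf v\|\big|\le\sqrt\eta$.

Mark by $\vee$ the matrix in which column $j$ is also set to zero. In that matrix the index $j$ is decoupled from the others, and $\|c_j\|_\vee^2\le2\eta$. Apply (4.7) and (4.8) with $a=\mathbf v$ and $b=c_j$. This gives w.o.p.
$$\|\mathbf v\|\le\|\mathbf v\|_\vee\le1,\qquad\|a_i\|_\vee\le(1+C\sqrt\eta)\|a_i\|\quad(i\ne j).$$
Given the moduli, the signs of $\mathbf v$ are independent of $\|\cdot\|_\vee$. Define $T$ and $U$ from $t_i=(Y^S_{ij})^2\|a_i\|_S^2$. Then (4.11) gives $\|a_j\|_S^2\prec\eta+T$, and, for $j\in S$,
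$$\mathbb E\|a_j\|_S^{2p}\le(1+\theta/4)\,\mathbb E\Big[\sum_it_i^p+C_pU\Big]+n^\varepsilon\psi^p.\tag{4.12}$$

Now let $m_s$ be the maximum of $\mathbb E\|a_j\|_S^{2p}$ over $j\in S$ and $|S|\le s$. For active $i$, (4.7) gives $\|a_i\|_S^2=(1+o(\theta))\|a_i\|_{S\cup i}^2$. The latter norm is independent of row $i$. Hence
$$\mathbb E\sum_it_i^p\le(1+o(\theta))(1-\theta)\,m_{s+1}.\tag{4.13}$$

*Step 3: the term $U$.* Fix $j\in S$ and $i\notin S$, and mark by $0$ the quantities for $Y^{S\cup i}$. Put
$$\mathsf a=\|a_i\|_0^2,\qquad\Xi=\sum_{l\neq j}(Y^{S\cup i}_{lj})^2\,|G^0_{b_ia_l}|^2 .$$
When $i$ is active, (4.8) gives
$$T-t_i\le C(T^0+\mathsf a\Xi),\qquad T^0\le C(T+\mathsf a\Xi).\tag{4.14}$$
Step 1 and Lemma 4.1 give $\Xi\prec1$. Since row $j$ is zero, (4.9) gives $|G^0_{c_ja_l}|\le2\eta\Lambda^0$ for $l\ne j$. Also $\sum_k|G^0_{c_ka_l}|^2\le\Lambda^0/\eta$. By (4.1), therefore,
$$\mathbb E_{\mathbf y_i}\big[(1+nY_{ij}^2)\,\Xi\big]\prec\eta^2+\frac{\Lambda^0}{n\eta}\prec n^{-\tau/2}.$$

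Use the first inequality of (4.14) and integrate over row $i$. Next, use that $i$ is active with conditional probability at least $1/2$, by Lemma 4.1, and apply the second inequality of (4.14). These two steps give
$$n\,\mathbb E\,t_i(T-t_i)^{p-1}\le C\,\mathbb E\,\mathsf a(T^0)^{p-1}+n^{-\tau/3}m_{s+1}\le C'\,\mathbb E\|a_i\|_S^2T^{p-1}+C'n^{-\tau/3}m_{s+1}.$$
Averaging over $i$ yields $\mathbb EU\le n^\varepsilon\psi\,\mathbb ET^{p-1}+o(\theta)m_{s+1}$.

By (4.11) and (4.13), $\mathbb ET^p\le m_{s+1}+C_p\mathbb EU$. Young's inequality now gives $\mathbb EU\le o(\theta)m_{s+1}+n^\varepsilon\psi^p$, for every $\varepsilon>0$. Inserting this and (4.13) in (4.12), we get
$$m_s\le(1-\theta/2)m_{s+1}+n^\varepsilon\psi^p .$$
As in Step 1, $\|a_j\|_S^2\prec\psi$ for $j\in S$. By (4.7), the same holds for active $j$. For the remaining $j$, we then have $\|a_j\|_S^2\prec\eta+T\prec\psi$. ∎

### 4.5. Replacing a row

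Let $\eta\ge\eta_0$, $2\eta\le h\le\delta$ and $\mu\ge1$. Put $\psi=\mu\eta^{1/3}$ and $\chi=\mu h^{1/3}$, and assume that $\chi\le1$. Let $\mathbf x=(x_u)_{u\in\mathcal U}$, where
$$x_u=\ell(\zeta_u)-\ell(\zeta_u'),\qquad\zeta_u,\zeta'_u\in\mathcal A\times[\eta,2\eta],\qquad|z_u-z'_u|\le h .$$
Write $\mathbf x^S=\mathbf x(Y^S)$.

**Proposition 4.5** (Cancellation at fourth order). *Suppose that, for small $S$, $(z,s)\in\mathcal A\times[\eta,\delta]$ and $x,y\in\mathcal V$,*
$$\Lambda^S(z,s)\prec\mu s^{1/3},\qquad\Lambda^S+\max_i|g^S_i|\prec n^{-\tau/2},\qquad G^S_{xy}\prec1.\tag{4.15}$$
*Let $V=[F]_{\chi n^{5\tau}}$, and suppose that $F$ and $V$ are polynomially bounded on the range of $\mathbf x$. Then, for fixed $D$ and $n^{-D}\le t\le1-n^{-D}$,*
$$\Big|\frac d{dt}\mathbb E_tF(\mathbf x^\varnothing)\Big|\le n^\varepsilon\chi\,\big(n\psi^4+n^{12\tau}+\mu^3\big)\,\mathbb E_tV(\mathbf x^\varnothing)+n^{-1}.$$

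*Proof.* By symmetry, the derivative is $n$ times the difference of the expectations in which row $1$ has law $\nu_1$ and law $\nu_0$. Both laws are bounded by $n^D\nu_t$, so all w.o.p. estimates remain valid under them.

*Step 0: preliminary bounds.* Join $\zeta_u$ to $\zeta_u'$ by raising the second coordinate to $h$, moving $z$ inside $\mathcal A$, and lowering the second coordinate again. Along this path, $\int\Lambda(z,s)s^{-1}|d\zeta|\prec\chi$. By (4.6),
$$G_{xy}(\zeta_u)-G_{xy}(\zeta_u')\prec\chi,\qquad x,y\in\mathcal V.\tag{4.16}$$
If $Y^S$ and $Y^{S'}$ differ in $m$ rows, the resolvent identity gives $|\nabla(\ell^S-\ell^{S'})|\le Cm(\Lambda^S+\Lambda^{S'})/s$. By Lemma 4.1,
$$|\mathbf x^S-\mathbf x^{S'}|_\infty\prec n^{4\tau}\chi.\tag{4.17}$$

From now on $S=\{1,2,3\}$, and the superscript $1$ stands for $\{1\}$. Let $w_{\mathbf u}$ be the supremum of $|\partial_{\mathbf u}F|$ on the sup-norm ball of radius $\chi n^{5\tau}/2$ around $\mathbf x^S$. It is independent of the first three rows. By (4.17), w.o.p. this ball contains $\mathbf x^{S'}$ for all $S'\subset S$, and $\sum_{\mathbf u} w_{\mathbf u}\le V(\mathbf x^\varnothing)$.

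Consider the vector $\mathbf g(s)=(G_{c_ka_i}(z,s))_k$. It satisfies
$$|\mathbf g(\delta)|_4\le\delta^{-1},\qquad|\partial_s\mathbf g|_\infty\le\Lambda/s,\qquad|\partial_s\mathbf g|^2\le\Lambda/s^3 .$$
Hence $|\partial_s\mathbf g|_4\prec\mu^{3/4}/s$, and $|\mathbf g|_4^4\prec n^{12\tau}+\mu^3$ on $[\eta,\delta]$. Let $v$ be a row or a uniform coordinate vector, independent of the matrix. Then
$$\mathbb E_v|G_{(0,v)a_i}|^4\le\frac Cn|\mathbf g|_4^4\prec\frac{n^{12\tau}+\mu^3}n.\tag{4.18}$$

Below, $\Gamma$ denotes $\psi$ plus the moduli of boundedly many entries of the kind in (4.18), taken at the points $\zeta_u,\zeta'_u$ with $u$ in $\mathbf u$. We have $\Gamma\prec1$. Call an error *admissible* if it has the form
$$O_\prec(w_{\mathbf u}\chi\Gamma^4)\qquad\text{or}\qquad O_\prec(w_{\mathbf u}\chi n^{8\tau-1}).$$
By (4.18), the expected sum over $\mathbf u$ of such errors, multiplied by $n$, obeys the asserted bound.

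*Step 1: Taylor expansion.* For real $v$, define in $Y^1$, at the point $\zeta_u$,
$$g(v)=G_{(0,v)a_1},\qquad\mathsf a=\|a_1\|^2,\qquad\mathsf b(v)=\|(0,v)\|^2 .$$
Let $g',\mathsf a',\mathsf b'$ be the same quantities at $\zeta_u'$. If row $1$ is active, (4.7) gives
$$x_u^\varnothing-x_u^1=\log\frac{|1+g|^2+\mathsf{ab}}{|1+g'|^2+\mathsf a'\mathsf b'}\qquad\text{at }v=\mathbf y_1 .$$
This is a convergent power series in $g'$, $g-g'$, their conjugates, $\mathsf{ab}$ and $\mathsf a'\mathsf b'$. Every monomial contains one of the factors $g-g'$, $\overline{g-g'}$, $\mathsf a$, $\mathsf a'$. We call these factors *small*. They are $O_\prec(\chi)$ by (4.16). Counting $\mathsf a$ and $\mathsf b$ separately, every factor is $O_\prec(\Gamma)$.

Expand $F$ to fourth order. Up to admissible errors, $F(\mathbf x^\varnothing)-F(\mathbf x^1)$ is a sum of terms
$$\mathcal Q^1(\mathbf y_1)=\partial_{\mathbf u}F(\mathbf x^1)\,Q^1(\mathbf y_1),$$
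with bounded coefficients and boundedly many terms for each $\mathbf u$ of length at most four. Each $Q^1$ is a product of $d\le4$ factors, at least one of them small, and is homogeneous of degree $d$ in $v$.

On the event that row $1$ is inactive, both sides are $O_\prec(n^{4\tau}\chi\sum w_{\mathbf u})$ by (4.16) and (4.17). This event has conditional probability $O_\prec(n^{4\tau-1})$, so its contribution is admissible.

Terms of odd degree have mean zero. Terms of degree two have the same mean under $\nu_0$ and $\nu_1$. It remains to treat $d=4$.

For a quartic form $Q$, put $\mathsf S(Q)=n^{-1}\sum_kQ(e_k)$, and let $\mathsf G(Q)$ be its mean under $\mathcal N(0,I/n)$. The identity $\mathbb E|\mathbf y|^4=1+O(1/n)$ gives $n^2\mathbb E_ty_1^2y_2^2=1-\lambda_t+O(1/n)$. This is where the normalization of the rows enters. It yields
$$\mathbb E_tQ(\mathbf y)=\lambda_t\mathsf S(Q)+(1-\lambda_t)\mathsf G(Q)+O\big((|\mathsf S(Q)|+|\mathsf G(Q)|)/n\big).\tag{4.19}$$
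For independent symmetric vectors $v,v'$ with covariance $I/n$, we also have
$$\mathbb EQ(v+v')=\mathbb EQ(v)+\mathbb EQ(v')+2\mathsf G(Q).\tag{4.20}$$
Applied to random signed coordinate vectors, (4.20) shows that $\mathsf S(Q^1)$ and $\mathsf G(Q^1)$ are $O_\prec(\chi)$. So the error in (4.19) is admissible.

Put $\mathsf s=\mathbb E\,\mathsf S(\mathcal Q^1)$ and $\mathsf g=\mathbb E\,\mathsf G(\mathcal Q^1)$. Write $\approx$ for equality up to expectations of admissible errors. It suffices to prove that $\mathsf s\approx\mathsf g$.

In the next two steps we assume that rows $2$ and $3$ are active in $Y^1$. The complementary event gives an admissible error, by Lemma 4.1 and the bound $Q\prec\chi$.

*Step 2: removing two more rows.* Let $k,l$ be independent uniform indices. We claim that
$$\mathbb E\mathcal Q^1(v)\approx\mathbb E\mathcal Q^S(v)\qquad\text{for }v=e_k,\ \ e_k\pm e_l,\ \ \mathbf y_2,\ \ \mathbf y_2\pm\mathbf y_3.\tag{4.21}$$
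Include in $\Gamma$ the entries $G^S_{xa_i}$ with $x\in\{b_2,b_3,c_k,c_l\}$ and $i\le3$. For $x,y$ among these seven vectors,
$$G^1_{xy}-G^S_{xy}=-\sum_{i=2,3}\big(G^S_{xa_i}G^1_{b_iy}+G^S_{xb_i}G^1_{a_iy}\big).$$
Since $G^1_{xy}\prec1$, this first gives $G^1_{xy}\prec\Gamma$. The right-hand side is then $O_\prec(\Gamma^2)$. It is $O_\prec(\psi\Gamma)$ if $x$ and $y$ lie in the same summand. By (4.16), its variation between $\zeta_u$ and $\zeta'_u$ is $O_\prec(\chi\Gamma)$.

Thus each factor of $Q$ changes by $O_\prec(\Gamma^2)$, and a small factor changes by $O_\prec(\chi\Gamma)$. Hence $Q^1(v)-Q^S(v)\prec\chi\Gamma^4$.

The same entry bounds hold for $Y^{\{1,2\}}$. Two applications of (4.7) therefore give $x_{u'}^1-x_{u'}^S\prec\Gamma$, with $\Gamma$ taken at the points of $u'$. Since $Q\prec\chi\Gamma^3$, changing the coefficient $\partial_{\mathbf u}F$ costs $\sum_{u'}O_\prec(w_{\mathbf uu'}\chi\Gamma^4)$. This proves (4.21).

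*Step 3: the eigenvector equation.* Let $v=e_2$ or $v=e_2\pm e_3$, and let $\tilde v=\mathbf y_2$ or $\tilde v=\mathbf y_2\pm\mathbf y_3$ accordingly. By (4.9), $H^1(v,0)=(0,\tilde v)-\bar z(0,v)$. Since $v_1=0$ and $\eta\le\psi^3$,
$$z\,g(v)=g(\tilde v)+O_\prec(\eta\psi),\qquad|z|^2\,\mathsf b(v)=\mathsf b(\tilde v)+O_\prec(\psi^2).$$
The first relation also holds for $g-g'$, with an additional error $O_\prec(h\Gamma)$, and $h\le\chi$. Therefore
$$\mathbb E\mathcal Q^1(v)\approx\omega\,\mathbb E\mathcal Q^1(\tilde v).\tag{4.22}$$
Here $\omega$ is a product of four numbers $1/z$ or $1/\bar z$ with $z\in\mathcal A$. It is deterministic and does not depend on $v$.

The law of $Y^1$ is invariant under permutations fixing $1$. The indices $1,k,l$ are distinct except with probability $O(1/n)$. Combining (4.20), (4.21) and (4.22), and averaging over the sign, we get
$$\mathsf s\approx\mathbb E\mathcal Q^1(e_2)\approx\omega\,\mathbb E\mathcal Q^S(\mathbf y_2),\qquad2\mathsf s+2\mathsf g\approx\mathbb E\mathcal Q^1(e_2\pm e_3)\approx\omega\big(2\,\mathbb E\mathcal Q^S(\mathbf y_2)+2\mathsf g\big).$$
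Subtracting gives $\mathsf g\approx\omega\mathsf g$. By (4.19), the first relation reads $\mathsf s\approx\omega(\lambda_t\mathsf s+(1-\lambda_t)\mathsf g)$. Hence
$$(1-\omega\lambda_t)(\mathsf s-\mathsf g)\approx0 .$$
Finally, $|\omega|\le1+Cn^{-1/2}$, so $|1-\omega\lambda_t|\ge\theta/2=n^{-o(1)}$. ∎

### 4.6. Proving Proposition 3.1

We use one resolvent estimate from the literature. For $W_n$, uniformly in $z\in\mathcal A$ and $0<\eta\le1$,
$$N(z,\eta)\prec1+n\eta^{4/3}.\tag{4.23}$$
This follows from the averaged local law [1, Theorem 5.2 and Lemma 3.3] and the monotonicity of $N$ in $\eta$; see also [7, Proposition 1].

All bounds below are for small $S$. For $\eta\ge1/n$ they hold simultaneously in $\zeta$, by a net argument.

*The outer circle.* Let $|z|=1+\delta$. Corollary 4.3, and (4.10) divided by $\eta$ as $\eta\to0$, give $\sup_\eta\Lambda^S/\eta\prec n^{1-2\tau}$. Lemma 4.2 gives $g_i^S(z,0)\prec n^{-\tau}$. By (4.6),
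$$\Lambda^S+\max_i|g_i^S|\prec n^{-\tau}\tag{4.24}$$
holds for $\eta\le n^{-1+\tau}$.

Suppose that (4.24) holds up to some $\eta$. By (4.6), the same quantity is $O_\prec(n^{-\tau/2})$ up to $n^{\tau/2}\eta$. On $[n^{-1+\tau},\delta]$, Corollary 4.3 gives $N^S\prec n^{1-\tau}\eta$. So Proposition 4.4 with $\psi=n^{-\tau}$ restores the bound on $\Lambda^S$, and (4.6) restores the bound on $g_i^S$. After boundedly many steps, (4.24) holds at $\eta=\delta$.

Every point of $\mathcal A$ is within $2\delta$ of the outer circle. Hence (4.24) holds on $\mathcal A\times\{\delta\}$, and so does $G^S_{xy}\prec1$.

*Descent.* Let $\eta_*=n^{-3/4+9\tau}$. We show that $\Lambda^S\prec\eta^{1/3}$ on $\mathcal A\times[\eta_*,\delta]$. This holds on $[\delta/2,\delta]$. Suppose that it holds down to $\eta_1\le\delta/2$, and take
$$\max(\eta_*,n^{-\tau/20}\eta_1)\le\eta\le\eta_1 .$$
By (4.6), the hypotheses (4.15) hold with $\mu=n^{\tau/10}$.

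Put $N_0=n\eta^{4/3}\ge n^{12\tau}$. Apply Proposition 4.5 with $h=2\eta$ to the single statistic $x=\ell(z,2\eta)-\ell(z,\eta)$ and to $F(x)=(1+x^2/N_0^2)^p$. Here $V\le C_pF/N_0$, so
$$\Big|\frac d{dt}\mathbb E_tF\Big|\le C_pn^\varepsilon\mu^5\eta^{1/3}\,\mathbb E_tF+n^{-1}\le\mathbb E_tF .$$
The two end intervals of length $n^{-D}$ are negligible for large $D$, since the derivative is polynomially bounded.

At $t=0$ there is w.o.p. no heavy cycle, and $Y$ can be coupled to equal $(1+O(e^{-cn}))W_n$ w.o.p. So (3.1) and (4.23) give $\mathbb E_0F\le n^\varepsilon$. Gronwall's inequality yields $N^\varnothing\prec N_0$ for every $t$.

By Lemma 4.1 and interlacing, $N^S\le N^\varnothing+O_\prec(n^{4\tau})\prec N_0$. Proposition 4.4 now gives $\Lambda^S\prec\eta^{1/3}$. The induction ends after boundedly many steps. One more use of (4.6) gives
$$\Lambda^S(z,\eta)\prec\eta^{1/3}+\frac{n^{12\tau}}{n\eta}\qquad\text{on }\mathcal A\times[\eta_0,\delta].\tag{4.25}$$

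*Conclusion.* By (4.25) and (4.6), the hypotheses (4.15) hold with $\eta=\eta_0$ and $\mu=n^{14\tau}$. Take $h=n^{-1/2}\log n$. Then $\chi\le n^{-1/6+15\tau}$ and $n\psi^4\le n^{56\tau}$. For $F$ as in Proposition 3.1, we obtain
$$|\mathbb E_1F-\mathbb E_0F|\le n^{-1/6+73\tau}\to0 .$$
The bound on $\rho(Y^\circ)$ is part of Corollary 4.3. ∎

## 5. Heavy cycles: proof of Proposition 3.2

Now $t=1$ and $G=G^\varnothing$. By Lemma 4.1, only cycles of length at most $K$ need be considered. We first show that the following four properties hold with probability tending to one.

*(i) $|B|\le n^{5\tau}$.* Indeed, $\mathbb E|B|\le n^{4\tau}\sum_k(1-\theta)^k$.

*(ii) Heavy cycles are disjoint.* If two of them meet, there is a heavy cycle together with an ear, that is, a chain of new edges with new inner vertices and with both ends on the cycle. The ear also has weight above $n^{-\tau}$. By (4.2), the expected number of such pairs is at most $CK^4n^{4\tau-1}$.

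*(iii) Every cycle satisfies $|Y_\gamma|\le1-n^{-\tau}$.* Otherwise all its entries exceed $1-n^{-\tau}$ in modulus. A unit row has at most one such entry. So the expected number of these cycles is at most $\sum_{k\geq 1}\pi_n^k/k$, where $\pi_n=\mathbb P(|\mathbf y_1|_\infty>1-n^{-\tau})\to0$.

*(iv) Let $P$ be the $B\times B$ matrix which keeps only the entries of $Y$ along heavy cycles, and let $\eta_1=n^{-24\tau}$. Then, for all $i,l\in B$ and $z\in\mathcal A$,*
$$|G_{b_ia_l}(z,\eta_1)+P_{il}/z|\le Cn^{-8\tau}.$$

To prove (iv), let $i^+$ be the successor of $i$ on its cycle, and write $b_i=Y_{ii^+}c_{i^+}+\tilde b_i$. Row $i^+$ of $Y^\circ$ is zero. So, by (4.9), the first part contributes $-P_{il}/z+O(\eta_1)$.

Let $\gamma\ni i$ and $\gamma'\ni l$ be the heavy cycles, and let $S$ be their vertex set. By (ii), $Y^\circ=Y^S$. For fixed $\gamma$ and $\gamma'$, equal or disjoint, $Y^S$ is independent of the rows in $S$. Hence
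$$\mathbb E\Big[|G^S_{\tilde b_ia_l}|^2\prod_{e\in\gamma\cup\gamma'}Y_e^2\Big]\le Cn^{-|S|-1}\eta_1^{-2}.$$
The entry is $O(\eta_1^{-2})$-Lipschitz in $z$, so a net of $O(n^{112\tau})$ points suffices. By Markov's inequality and a union bound, (iv) fails on (ii) with probability at most $CK^4n^{180\tau-1}+o(1)$.

Now consider the $2|B|\times2|B|$ matrix
$$\mathsf M(\zeta)=\begin{pmatrix}G_{b_ia_l}&G_{b_ib_l}\\G_{a_ia_l}&G_{a_ib_l}\end{pmatrix}_{i,l\in B}.$$
The difference between $\ell$ for $Y(s)$ and for $Y^\circ$ is $\log|\det(I+s\mathsf M)|$.

By (iv), (4.25) and (4.6), on $\mathcal A\times[\eta_0,\eta_1]$ the matrix $\mathsf M$ differs from $-\operatorname{diag}(P/z,P^\top/\bar z)$ by at most $n^{-8\tau+\varepsilon}$ entrywise. By (i), the difference is at most $2n^{-3\tau+\varepsilon}$ in operator norm.

On a cycle $\gamma$ of length $k$,
$$(I-sP/z)^{-1}=(1-s^kY_\gamma/z^k)^{-1}\sum_{j<k}(sP/z)^j .$$
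By (iii), this has norm at most $CKn^\tau$. Hence $\|(I+s\mathsf M)^{-1}\|_{\rm op}\le n^{2\tau}$, and
$$\big|\nabla_\zeta\log|\det(I+s\mathsf M)|\big|\le C|B|^2n^{2\tau}\Lambda/\eta\le Cn^{12\tau}\Lambda/\eta .$$
Integrate along the path of Step 0 in Section 4.5. Every increment changes by at most $n^{-1/6+28\tau}$, uniformly in $s$. ∎

## 6. The Gaussian case: proof of Proposition 3.3

Put $I(z)=|z|^2-1-\log|z|^2$. We use three known facts about $W_n$.

- The mean density of non-real eigenvalues is at most $\frac n\pi e^{-n|z|^2}\sum_{k\le n-2}(n|z|^2)^k/k!$ [11]. This is at most $n/\pi$, and at most $\frac n\pi e^{-nI(z)}$ for $|z|\ge1$.
- The mean density of real eigenvalues is $O(\sqrt n)$ [12].
- The largest modulus of a real eigenvalue is at most $1+O_{\mathbb P}(n^{-1/2})$ [21].

We also need a crude bound. The number $|(W_n-z)^{-1}e_i|^{-1}$ is the distance from row $i$ of $W_n-z$ to the span of the other rows. Gaussian anti-concentration therefore gives, for all $z$ and $R>0$,
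$$\mathbb P(\mathcal R(z)\ge R)\le Cn^2/R.\tag{6.1}$$

**Lemma 6.1** (Resolvent tail). *Let $z=x+\mathrm iy\in\mathcal A$ satisfy $|z|\le1+2n^{-1/2}\log n$ and $|y|\ge n^{-1/2-\tau/10}$. Then, for $R\ge R_0:=n^{3/4+\tau/2}$,*
$$\mathbb P(\mathcal R(z)\ge R)\le CR^{-2}\big(n^{3/2+\tau/5}e^{-nI(z)}+1\big).$$

*Proof.* The computation adapts the reduction to an invariant plane in [11]. Let $u=(W_n-z)^{-1}e_1$ and $q=R/\sqrt{2n}$. By orthogonal invariance and the Paley–Zygmund inequality, $\mathbb P(\mathcal R\ge R)\le C\,\mathbb P(|u|\ge q)$.

The matrix $U=(\operatorname{Re}u,\operatorname{Im}u)$ has rank two almost surely. It solves
$$W_nU=UZ+(e_1,0),\qquad Z=\begin{pmatrix}x&y\\-y&x\end{pmatrix}.$$
By the Kac–Rice formula, the density of $U$ is the Gaussian density of $W_nU$ at $UZ+(e_1,0)$, multiplied by the conditional expectation $\mathcal J$ of $|\det(W_n-z)|^2$.

Write $U=OT$, where $O$ is an $n\times2$ orthonormal frame and $T$ is a $2\times2$ matrix. With $dO$ the uniform probability, Lebesgue measure becomes
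$$\frac{(2\pi)^{n-2}}{(n-2)!}|\det T|^{n-2}\,dO\,dT,$$
as one checks on a Gaussian. Put $Z_T=TZT^{-1}$ and $v=O^\top e_1$, and let $\mathbf t^\top$ be the first row of $T^{-1}$. Stirling's formula gives
$$\mathbb P(|u|\ge q)\le Cn^{3/2}e^n\int_{\|T\|_F\ge q}\mathbb E_v\big[\mathcal Je^{-n\Psi/2}\big]\frac{dT}{(\det T)^2},\qquad\Psi=\|Z_T\|_F^2+2v^\top Z_T\mathbf t+|\mathbf t|^2 .$$
Here $v$ has density $\frac{n-2}{2\pi}(1-|v|^2)^{(n-4)/2}\le Cne^{-n|v|^2/2}$ on the unit disk.

Complete $O$ to an orthonormal basis, in which $e_1=(v,v_\perp)$. The last $n-2$ columns of $W_n$ form independent Gaussian blocks $W'$, of size $2\times(n-2)$, and $W''$. Since $Z_T-z$ is singular,
$$\det(W_n-z)=\mathbf t^\top\operatorname{adj}(Z_T-z)\big[v\det(W''-z)-W'\operatorname{adj}(W''-z)v_\perp\big].$$
The row vector in front has squared norm $y^2\|T^{-1}\|_F^2$. The first two coefficients of (4.5), whose proof applies to $W''$, give
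$$\mathbb E|\det(W''-z)|^2\le C\sqrt n\,|z|^{2n},\qquad\mathbb E\|\operatorname{adj}(W''-z)\|_F^2\le Cn^2|z|^{2n}.$$
By orthogonal invariance, it follows that $\mathcal J\le C|z|^{2n}y^2\|T^{-1}\|_F^2(1+\sqrt n|v|^2)$.

Let $\varrho\ge\varrho/\kappa$ be the singular values of $T$, and put $\Delta=|y|(\kappa-1/\kappa)$. The singular values $s_1\ge s_2$ of $Z_T$ satisfy $s_1s_2=|z|^2$ and $s_1-s_2=\Delta$. After integrating out the angles,
$$\frac{dT}{(\det T)^2}=C(\kappa-1/\kappa)\frac{d\kappa}\kappa\frac{d\varrho}\varrho .$$
Use $\|T^{-1}\|_F^2\le2\kappa^2/\varrho^2$ and $|y|\,d\kappa\le d\Delta$, and integrate over $\varrho\ge q/\sqrt2$. This gives
$$\mathbb P(|u|\ge q)\le\frac{Cn^{3/2}}{q^2}\int_0^\infty\kappa\,\Delta\,\Omega(\Delta)\,d\Delta,\qquad\Omega(\Delta)=\sup_T\,e^n|z|^{2n}\,\mathbb E_v\big[(1+\sqrt n|v|^2)e^{-n\Psi/2}\big].$$
The supremum is over $T$ with the given $\Delta$ and with $\|T\|_F\ge q$.

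Suppose first that $\Delta\le\Delta_0:=n^{-1/2}\log^2n$. Then $\kappa\le n^{\tau/5}$ and $|\mathbf t|\le\sqrt2\kappa/q\le n^{-1/4-\tau/4}$. Consequently $n(|Z_T\mathbf t|^2-|\mathbf t|^2)\le1$ and $\sqrt n|Z_T\mathbf t|^2\le1$. Gaussian integration in $v$ gives $\Omega\le Ce^{-nI(z)-n\Delta^2/2}$. This range contributes at most $Cq^{-2}n^{1/2+\tau/5}e^{-nI(z)}$.

For $\Delta>\Delta_0$, use $\Psi\ge s_2^2+s_1^2(1-|v|^2)$ and the exact density of $v$. A Gamma integral gives
$$\Omega\le Cn^2s_1^2\big(s_2^2e^{1-s_2^2}\big)^{n/2}.$$
Here $s_2\le\min(1-\Delta_0/4,\,2/\Delta)$, $s_1\le2+\Delta$ and $\kappa\le1+n\Delta$. So this range contributes $O(q^{-2}n^{-D})$ for every $D$. ∎

*Proof of Proposition 3.3.* (a) Let $r$ be $r_n(x)$ or $r_+=1+n^{-1/2}\log n$. Put $d=n^{-1/2-\tau/100}$, and consider the annulus $||z|-r|\le d$. On it, $e^{-nI}\le n^{-1/2+o(1)}$.

By the facts recalled above, the annulus contains no eigenvalue with probability tending to one. In that case $\varphi=\log^+(\mathcal R/R_0)$ is subharmonic there, and
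$$\max_{|z|=r}\varphi\le\frac1{\pi d^2}\int_{||z|-r|\le d}\varphi .$$
Use (6.1) on the strip $|y|<n^{-1/2-\tau/10}$ and Lemma 6.1 outside it. The expectation of the right-hand side is at most
$$Cd^{-1}\big(n^{-1/2-\tau/10}\log n+n^{-1/2-\tau/2}\big)\to0 .$$
So $\mathcal R\le2R_0$ on both circles with probability tending to one. Since $\mathbb P(\rho(W_n)<r_+)\to1$, the maximum principle extends this bound to $|z|=1+\delta$. By (3.2), $J\le12n^{-\tau}$ on these circles.

(b) Separating the singular values above and below $\eta_0$ gives
$$0\le\ell(z,\eta_0)-\ell(z,0)\le5\big(1+N(z,\eta_0)\big)\log(1+\eta_0^2\mathcal R^2).$$
By (4.23), $N(z,\eta_0)\prec1$. By (6.1), the logarithm has second moment $O(\log^2n)$ everywhere. By Lemma 6.1, it has mean $O(n^{-\tau})$ outside the strip. In the variable $w$, the strip has width $2n^{-\tau/10}$, and it eventually avoids every fixed point allowed in the statement. Both assertions follow. ∎

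## References

1. J. Alt, L. Erdős, T. Krüger, Spectral radius of random matrices with independent entries, *Probab. Math. Phys.* 2 (2021).
2. C. Bordenave, P. Caputo, D. Chafaï, Spectrum of non-Hermitian heavy tailed random matrices, *Comm. Math. Phys.* 307 (2011).
3. C. Bordenave, D. Chafaï, D. García-Zelada, Convergence of the spectral radius of a random matrix through its characteristic polynomial, *Probab. Theory Related Fields* 182 (2022).
4. A. Borodin, C. D. Sinclair, The Ginibre ensemble of real random matrices and its scaling limits, *Comm. Math. Phys.* 291 (2009).
5. S. Chatterjee, A generalization of the Lindeberg principle, *Ann. Probab.* 34 (2006).
6. V. Chernozhukov, D. Chetverikov, K. Kato, Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors, *Ann. Statist.* 41 (2013).
7. G. Cipolloni, L. Erdős, D. Schröder, Edge universality for non-Hermitian random matrices, *Probab. Theory Related Fields* 179 (2021).
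8. G. Cipolloni, L. Erdős, D. Schröder, Y. Xu, On the rightmost eigenvalue of non-Hermitian random matrices, arXiv:2206.04448.
9. G. Cipolloni, L. Erdős, Y. Xu, Universality of extremal eigenvalues of large random matrices, arXiv:2312.08325.
10. S. Coste, Y. Zhu, The spectral edge of sparse directed Erdős–Rényi graphs, arXiv:2609.18369.
11. A. Edelman, The probability that a random real Gaussian matrix has $k$ real eigenvalues, related distributions, and the circular law, *J. Multivariate Anal.* 60 (1997).
12. A. Edelman, E. Kostlan, M. Shub, How many eigenvalues of a random matrix are real?, *J. Amer. Math. Soc.* 7 (1994).
13. Q. François, J. Heiny, X. Hu, Characteristic polynomial of self-normalized random matrices, arXiv:2608.28169.
14. Y. He, Edge universality of sparse Erdős–Rényi digraphs, arXiv:2304.04723.
15. Y. He, J. Huang, The oriented Kesten–McKay law for random regular digraphs, arXiv:2609.05297.
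16. J. Heiny, M. Louvaris, Spectrum of non-Hermitian self-normalized random matrices with heavy tails, arXiv:2611.17064.
17. L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.
18. J. Huang, T. McKenzie, H.-T. Yau, Ramanujan property and edge universality of random regular graphs, arXiv:2412.20263.
19. A. Knowles, J. Yin, Anisotropic local laws for random matrices, *Probab. Theory Related Fields* 169 (2017).
20. N. S. Pillai, J. Yin, Edge universality of correlation matrices, *Ann. Statist.* 40 (2012).
21. B. Rider, C. D. Sinclair, Extremal laws for the real Ginibre ensemble, *Ann. Appl. Probab.* 24 (2014).
22. T. Tao, V. Vu, Random matrices: universality of local spectral statistics of non-Hermitian matrices, *Ann. Probab.* 43 (2015).
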